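\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\renewcommand{\P}{\mathbb P}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Lel}{Lel}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Small points on curves for endomorphisms of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamical Manin--Mumford conjecture over $\C$, and the dynamical
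Bogomolov conjecture over $\Qb$, for every endomorphism of $\P^2$ of degree at
least $2$. The proof lifts the equidistribution of small points to a space of
holomorphic graphs.
\end{abstract}

\maketitle

\section{Introduction}

An endomorphism $f$ of a complex projective variety is \emph{polarized} if
$f^*L\simeq L^{\otimes d}$ for an ample line bundle $L$ and an integer $d\ge2$.
A point or an irreducible subvariety is \emph{preperiodic} if its forward orbit
is finite. Over $\Qb$, the \emph{canonical height}
$\hat h=\lim d^{-n}h_L\circ f^n$ is non-negative and vanishes exactly at the
preperiodic points. A \emph{small sequence} is a sequence of pairwise distinct
points whose canonical heights tend to $0$. The model for our results is a
theorem of Raynaud \cite{Ra83}, Ullmo \cite{Ul98}, and Zhang \cite{Zh98}, which
we recall for curves.

\begin{theorem}\label{t:abelian}
Let $f$ be the multiplication by $2$ on an abelian variety over $\Qb$, and let
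$Z$ be an irreducible curve. Then these three properties are equivalent:
\begin{enumerate}
\item $Z$ is preperiodic;
\item $Z$ contains infinitely many preperiodic points;
\item $Z$ contains a small sequence.
\end{enumerate}
They hold precisely when $Z$ is a torsion translate of an elliptic subgroup.
\end{theorem}

The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are elementary for every
polarized endomorphism. Zhang \cite{Zh95,Zh06} conjectured the converses, for
subvarieties of any dimension. The implications (2)$\Rightarrow$(1) and
(3)$\Rightarrow$(1) are known as the \emph{dynamical Manin--Mumford} and
\emph{dynamical Bogomolov conjectures}. Ghioca, Tucker, and Zhang \cite{GTZ11}
gave counterexamples on squares of elliptic curves with complex multiplication,
and proposed an amended statement. On $\P^1\times\P^1$, Ghioca, Nguyen, and Ye
\cite{GNY19} proved the following.

\begin{theorem}\label{t:gny}
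Let $g_1,g_2$ be rational maps of the same degree $d\ge2$ over $\Qb$, neither of
which is a Latt\`es map. Every irreducible curve in $\P^1\times\P^1$ containing
a small sequence for $(g_1,g_2)$ is preperiodic.
\end{theorem}

To our knowledge, both conjectures have remained open on $\P^2$. Fakhruddin
\cite{Fa14} proved the Manin--Mumford statement for generic endomorphisms, whose
coefficients are transcendental. Dujardin, Favre, and Ruggiero \cite{DFR} proved
it for regular polynomial endomorphisms of $\C^2$, provided that $Z$ has a point
at infinity which is not eventually superattracting. We settle both conjectures
on $\P^2$, where no amendment turns out to be needed.

\begin{theorem}\label{t:main}
Let $f$ be an endomorphism of $\P^2$ of degree $d\ge2$ defined over $\Qb$. Every
irreducible curve containing a small sequence is preperiodic.
\end{theorem}

\begin{theorem}\label{t:complex}
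Let $f$ be an endomorphism of $\P^2(\C)$ of degree $d\ge2$. Every irreducible
curve containing infinitely many preperiodic points is preperiodic.
\end{theorem}

The method comes from stability theory. Berteloot, Bianchi, and Dupont
\cite{BBD18} introduced \emph{webs}, which are invariant measures $\M$ for the
dynamics $\F$ induced on a space $\J$ of holomorphic graphs. Bianchi and
Br\'evard \cite{BB} lifted an equidistribution theorem from points to the graphs
through these points, using the natural extension of $(\J,\F,\M)$ and the
contraction of inverse branches on nice balls. We apply this idea to the
equidistribution of small points. Our graphs are pieces of the curves $f^j(Z)$,
and a coordinate of $\P^2$ takes the place of the parameter.

If $Z$ is a counterexample, these graphs equidistribute towards a web. In
Section \ref{s:web} we show that its tangent directions are invariant under
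\emph{all inverse branches} of $f$. In Section \ref{s:alg} we deduce that $f$
preserves an algebraic structure. In Section \ref{s:proof} this reduces the
problem to Theorems \ref{t:abelian} and \ref{t:gny}.

Several other ideas are borrowed. The counting and intersection of graphs follow
the theory of laminar and woven currents \cite{BLS93,Du04,DDG10}. Ji and Xie
\cite{JX26} recently applied such currents to small curves in one-parameter
families. Lemma \ref{l:total} is modelled on the Hilbert space arguments of
\cite{BFJ08}. Siu's theorem is used to algebraize dynamical objects in
\cite{DFG23}, and Lemma \ref{l:foliation} is a polarized version of results of
Favre and Pereira \cite{FP11,FP15}.

\section{The web associated to a curve with small points}\label{s:web}

\subsection{Preliminaries and statement}

Let $f$ be an endomorphism of $\P^2$ of degree $d\ge2$, and $\omega$ the
Fubini--Study form giving area $1$ to lines. The forms
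$\omega_j:=d^{-j}(f^j)^*\omega$ converge to the Green current $T$, with uniform
convergence of potentials. The measure $\mu:=T\wedge T$ is ergodic, integrates
quasi-psh functions, and satisfies $f^*\mu=d^2\mu$. We set $J:=\Supp\mu$. The
preimages of a general point equidistribute towards $\mu$, see \cite{DS10}.

The map $f$ is a \emph{Latt\`es map} if $f\circ q=q\circ F$ for an affine
self-map $F$ of an abelian surface $A$ and a ramified Galois covering
$q\colon A\to\P^2$. By \cite{BD05}, this holds whenever $\mu$ is absolutely
continuous. With the equidistribution of preimages, this gives:
\begin{itemize}
\item[{\bf (L)}] if a non-zero finite absolutely continuous measure $\lambda$
satisfies $f^*\lambda=d^2\lambda$, then $f$ is a Latt\`es map. In particular,
$\mu$ is singular for all other maps.
\end{itemize}

Let $\hat\mu$ be the natural extension of $\mu$. For a backward orbit
$\hat x=(x_{-n})$, let $g_n$ be the inverse branch of $f^n$ sending $x_0$ to
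$x_{-n}$. By \cite{BrD99}, there is $a>0$ such that, for almost every $\hat x$,
all the $g_n$ are defined on some ball around $x_0$ and satisfy there
\begin{equation}\label{e:contract}
\Lip g_n\le C(\hat x)e^{-an}.
\end{equation}
A ball is \emph{$\epsilon$-nice} if it carries at least $(1-\epsilon)d^{2n}$
inverse branches of $f^n$ for every $n$, and \emph{nice} if this holds with
$\epsilon=1/2$. Thus $\mu$-almost every point is the center of an
$\epsilon$-nice ball, for every $\epsilon>0$.

In this section, currents are positive, closed, and of bidegree $(1,1)$. We
write $\Lel$ for Lelong numbers. If $R$ has bounded potentials and $h,h'$ are
differences of bounded quasi-psh functions, then
\begin{equation}\label{e:rule}
h\Theta=h'\Theta'\quad\Longrightarrow\quad h\,R\wedge\Theta=h'\,R\wedge\Theta'.
\end{equation}
This follows from the Bedford--Taylor convergence theorem, by regularizing the
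potentials of $R$. The non-pluripolar product
$\langle\Theta\wedge\Theta'\rangle$ of \cite{BEGZ10} is symmetric, bilinear, and
local in the plurifine topology. It is at most $\Theta\wedge\Theta'$ when one
factor has bounded potentials.

Let $\J$ be the Polish space of pointed smooth formal curves in $\P^2$, with the
topology of convergence of all jets. Off the critical set, $f$ induces a
continuous map $\F$ on $\J$. Given affine coordinates $(z,w)$, an open square
$Q\subset\C$, and a holomorphic function $\phi$ on $Q$, let $\Gamma_\phi$ be the
graph $\{w=\phi(z)\}$. The measure $T\wedge[\Gamma_\phi]$ has no atoms. Taking
germs, we also view it as a measure on $\J$. For a finite measure $\nu_Q$ on
such functions, set
\[
\M_Q:=\int T\wedge[\Gamma_\phi]\,d\nu_Q(\phi),\qquad
\Pi_\phi:=\int_{\phi'\ne\phi}[\Gamma_\phi]\wedge[\Gamma_{\phi'}]\,d\nu_Q(\phi').
\]
Until the end of Section \ref{s:alg} we make the following assumption.
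\begin{itemize}
\item[{\bf (Z)}] The map $f$ and the geometrically irreducible curve $Z$ are
defined over a number field $K\subset\C$, the curve $Z$ contains a small
sequence, and the curves $Z_j:=f^j(Z)$ are pairwise distinct.
\end{itemize}

\begin{proposition}\label{p:web}
Assume that $f$ is not a Latt\`es map. There exist a probability measure $\M$ on
$\J$, affine coordinates, and countably many pairs $(Q,\nu_Q)$ such that:
\begin{itemize}
\item[{\bf (M1)}] $\M$ is $\F$-invariant and projects to $\mu$;
\item[{\bf (M2)}] $\M_Q\le\M\ll\sum_Q\M_Q$, and every graph in $\Supp\nu_Q$ is a
limit of graphs contained in the curves $Z_j$;
\item[{\bf (M3)}] there is a Borel field of directions $\tau$ on $\P^2$ to which
$\nu_Q$-almost every graph is tangent almost everywhere, with respect to area;
\item[{\bf (M4)}] the conditional law $m_x$ of the tangent direction of a germ,
given its base point $x$, satisfies $(Df_x)_*m_x=m_{f(x)}$ for $\mu$-almost
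every $x$;
\item[{\bf (M5)}] in any nice ball, each point lies on a $\nu_Q$-null set of
graphs, and $\Pi_\phi\le T\wedge[\Gamma_\phi]$ for $\nu_Q$-almost every $\phi$.
\end{itemize}
\end{proposition}

\subsection{Heights}

Set $\sigma_j:=[Z_j]/\deg Z_j$, so that $f_*\sigma_j=d\sigma_{j+1}$. Let
$V_\infty$ be the countable union of all the curves defined over $\Qb$.

\begin{lemma}\label{l:heights}
The following properties hold.
\begin{enumerate}
\item $T\wedge\sigma_j\to\mu$.
\item For fixed $i$, we have $\int\hat h\,d(\sigma_i\wedge\sigma_j)\to0$ as
$j\to\infty$.
\item Let $\lambda_n$ be finitely supported $\mathrm{Gal}(\Qb/K)$-invariant
probability measures with $\int\hat h\,d\lambda_n\to0$. Every limit $\lambda$ of
the $\lambda_n$ satisfies $\lambda\le\mu$ outside $V_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be $\P^2$ or one of the $Z_j$. It has canonical height zero by Zhang's
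inequalities \cite{Zh95}. Yuan's theorem \cite{Yu08} states that, at every place
$v$, the Galois orbits of a small sequence of $Y$ leaving every proper
subvariety equidistribute towards the canonical probability measure $\mu_{Y,v}$.
At the given complex place this measure is $\mu$, respectively
$T\wedge\sigma_j$. Since the $Z_j$ are distinct, a diagonal argument gives
$\mu_{Z_j,v}\to\mu_{\P^2,v}$ for every $v$. This contains (1).

Let $s$ be an equation of $Z_i$. By the Mahler formula \cite{CLT09}, for
$Y\ne Z_i$ the height of the cycle $Z_i\cdot Y$ is
\[
\deg Y\cdot\sum_v n_v\int\log\|s\|_v\,d\mu_{Y,v},
\]
where the metrics are the canonical ones and the $n_v$ are the usual weights.
For $Y=\P^2$ this vanishes. Outside a finite set of places we have
$\|s\|_v\le1$, and the integral for $Y=\P^2$ is zero. At the remaining places,
$\log\|s\|_v$ is upper semicontinuous. Hence the upper limit of the sum for
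$Y=Z_j$ is at most $0$, which proves (2).

Take a continuous function $\chi\ge0$ and $\epsilon>0$. By Yuan's theorem, there
are a curve $V$ over $K$ and $\delta>0$ such that the average of $\chi$ on any
Galois orbit of height less than $\delta$ outside $V$ is at most
$\int\chi\,d\mu+\epsilon$. Since $\P^2\setminus V$ is open, we get
$\int_{\P^2\setminus V}\chi\,d\lambda\le\int\chi\,d\mu+\epsilon$. This gives (3).
\end{proof}

\subsection{Measures on graphs}

Set $S_n:=\frac1n\sum_{n\le j<2n}\sigma_j$. We pass to a subsequence along which
$S_n\to S$ and the area measures of the $S_n$, lifted to $\P(T\P^2)$ by their
tangent directions, converge to a measure $\tilde\sigma$. Then
\begin{equation}\label{e:S}
f_*S=dS\qquad\text{and}\qquad T\wedge S=\mu .
\end{equation}
In particular, $S$ has no mass on curves. Write $S=T+dd^cu$ with
$\int u\,d\mu=0$, and set $T_M:=T+dd^c\max(u,-M)$. Let $\mathcal R$ consist of
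$T$ and of the $T_M$ with $M\in\mathbb N$.

Almost every choice of affine coordinates has the following properties. The
common point $o$ of the vertical lines lies on no $Z_j$, and $\Lel(S,o)=0$. The
vertical directions have zero $\tilde\sigma$-measure. The line at infinity has no
mass for $\omega\wedge S$, nor for $\Theta\wedge S$ with $\Theta\in\mathcal R$.

For $r=2^{-l}$, let $\mathcal Q_r$ be the dyadic grid of size $r$ in the
$z$-plane, translated by $t\in[0,1]^2$. Given a smooth function $0\le\chi\le1$
with compact support in the unit square, let $\chi_Q$ be its rescaling to $Q$,
and $\chi_r:=\sum_{Q\in\mathcal Q_r}\chi_Q$. The average of $\chi_r(z)$ over $t$
is $\int\chi$. By Fatou's lemma, we can fix $t$ such that
\begin{equation}\label{e:grid}
\inf_\chi\ \liminf_{r\to0}\int(1-\chi_r)\,\Theta\wedge S=0
\qquad\text{for all }\Theta\in\mathcal R .
\end{equation}

Let $\J_Q$ be the set of holomorphic functions on $Q$ whose graph has area at
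most $1/2$. It is a normal family, since a Zalcman rescaling would produce a
vertical line, of area $1$. So $\J_Q\cup\{\infty\}$ is compact.

Let $\iota\colon\tilde Z\to Z$ be the normalization, of genus $g$. The function
$z\circ f^j\circ\iota$ has degree $N_j=d^j\deg Z$ and $2N_j+2g-2$ critical
points. Among the components of the preimage of $Q$, keep those of degree one
which give an element of $\J_Q$, with weight $1/N_j$ each. Averaging over
$n\le j<2n$ defines a measure $\nu_{n,Q}$ on $\J_Q$. A component of degree
$e\ge2$ contains at least $e/2$ critical points, and at most $2N_j$ components
in all have area larger than $1/2$. Therefore
\begin{equation}\label{e:defect}
\sum_{Q\in\mathcal Q_r}(1-\|\nu_{n,Q}\|)\le 6+4g .
\end{equation}
After extraction, $\nu_{n,Q}\to\nu_Q$ for all $Q$. Since $\Lel(S,o)=0$, the
vertical slices of $S$ in $\C^2$ have mass $1$, and so $\nu_Q(\{\infty\})=0$.
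Set $S_Q:=\int[\Gamma_\phi]\,d\nu_Q\le S$.

\begin{lemma}\label{l:geometric}
For every $\Theta\in\mathcal R$, we have
$\displaystyle\liminf_{r\to0}\Big\|\Theta\wedge S-\sum_{Q\in\mathcal Q_r}\Theta\wedge S_Q\Big\|=0$.
\end{lemma}

\begin{proof}
We work on the blow-up of $o$, where the projection $z$ is proper. The current
$R_Q:=S-S_Q$ is positive and closed over $Q$, and its vertical slices have mass
$1-\|\nu_Q\|$.

We first check that $\sum_{Q\in\mathcal Q_r}\int\omega\wedge R_Q\to0$. In a
fixed ball of $\C^2$, the part of the discarded components where the slope is at
most $L$ has weighted area $O(L^2r^2)$, by \eqref{e:defect}. As $n\to\infty$,
the area of the other part is bounded by the $\tilde\sigma$-measure of the
directions of slope at least $L$, which is small for large $L$. Outside a large
ball, we use $R_Q\le S$.

Write $\Theta=\omega+dd^c\psi$, and let $\psi_i$ be smooth $\omega$-psh
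functions decreasing to $\psi$. With $\eta_i:=\psi_i-\psi$, we have
\[
e_i:=\int d\eta_i\wedge d^c\eta_i\wedge S\le\int\eta_i\,\Theta\wedge S\to0 .
\]
By \eqref{e:defect}, the sum $\sum_Q\int d\chi_Q\wedge d^c\chi_Q\wedge R_Q$ is
bounded independently of $r$. Integration by parts and the Cauchy--Schwarz
inequality give
\[
\sum_{Q\in\mathcal Q_r}\int\chi_Q\,\Theta\wedge R_Q
\le C_i\sum_{Q\in\mathcal Q_r}\int\omega\wedge R_Q+C_\chi\sqrt{e_i}.
\]
So the left-hand side tends to $0$ with $r$. We conclude by \eqref{e:grid}.
\end{proof}

\begin{lemma}\label{l:square}
We have $\Pi_Q:=\int\Pi_\phi\,d\nu_Q\le\mu$ outside $V_\infty$, and
$\langle S\wedge S\rangle\le\mu$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:heights}(2), we can choose $n'\ge2n$ in our subsequence so that
the mean height of $S_n\wedge S_{n'}$ tends to $0$. Isolated intersections of
graphs persist under perturbation. Hence every limit of $S_n\wedge S_{n'}$
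dominates $\Pi_Q$, and Lemma \ref{l:heights}(3) gives the first assertion.

Let $U$ be a local potential of $S_Q$. If $U|_{\Gamma_\phi}\not\equiv-\infty$,
its Laplacian is $\Pi_\phi$. Averaging over $\phi$, we get
$dd^c\max(U,-N)\wedge S_Q\le\Pi_Q$ on $\{U>-N\}$. So
$\langle S_Q\wedge S_Q\rangle\le\Pi_Q$, and therefore
$\langle S_Q\wedge S_Q\rangle\le\mu$. Over $Q$, we have
$\langle S\wedge S\rangle\le\langle S_Q\wedge S_Q\rangle+2\langle S\wedge R_Q\rangle$.
Thus, on $\{u>-M\}$,
\[
\langle S\wedge S\rangle\le\mu+2\Big(T_M\wedge S-\sum_{Q\in\mathcal Q_r}T_M\wedge S_Q\Big).
\]
We apply Lemma \ref{l:geometric} and let $M\to\infty$.
\end{proof}

\subsection{Invariance under inverse branches}

Let $I(\Theta,\Theta')$ be the mass of $\langle\Theta\wedge\Theta'\rangle$. We
use three results of Darvas, Di Nezza, and Lu \cite{DDL18,DDL21}.
\begin{itemize}
\item \emph{Monotonicity}: within fixed cohomology classes, $I$ does not
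decrease when the potentials are replaced by larger ones.
\item \emph{Log-concavity}:
$I(\Theta,\Theta')^2\ge I(\Theta,\Theta)\,I(\Theta',\Theta')$.
\item \emph{Domination}: let $\varphi\le\psi$ be $\omega$-psh functions with the
same positive non-pluripolar Monge--Amp\`ere mass. If $\varphi=\psi$ almost
everywhere for $\langle(\omega+dd^c\varphi)^2\rangle$, then $\varphi=\psi$.
\end{itemize}

\begin{lemma}\label{l:contact}
We have $u\le0$ on $\P^2$, $u=0$ on $J$, and $\langle T\wedge S\rangle=\mu$.
\end{lemma}

\begin{proof}
Take $M$ with $\mu(u=-M)=0$, and set $h:=\max(u+M,0)$. As $hS=hT_M$, it follows
from \eqref{e:rule} and \eqref{e:S} that $T\wedge T_M=\mu$ on $\{u>-M\}$. This
gives the last assertion. The same equality is clear on the open set $\{u<-M\}$,
so it holds everywhere by comparing masses.

Hence $dd^ch\wedge T=0$ and $\int dh\wedge d^ch\wedge T=0$. By the
Cauchy--Schwarz inequality, $\Theta:=hT$ is closed. It is dominated by a
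multiple of $T$, so it has bounded potentials. By \eqref{e:rule}, we have
$\Theta\wedge T=h\mu$ and $\Theta\wedge\Theta=h^2\mu$. B\'ezout's theorem gives
$\int h^2d\mu=(\int h\,d\mu)^2$, so $h$ is constant almost everywhere. Letting
$M\to\infty$, we get $u=0$ $\mu$-almost everywhere. Upper semicontinuity gives
$u\ge0$ on $J$. Domination, applied to the potentials of $T$ and
$T+dd^c\max(u,0)$, gives $u\le0$.
\end{proof}

\begin{lemma}\label{l:total}
We have $f^*S=dS$.
\end{lemma}

\begin{proof}
Set $u_1:=u/2$, $u_2:=d^{-1}u_1\circ f$, $u_3:=\max(u_1,u_2)$, and
$\Theta_i:=T+dd^cu_i$. By Lemma \ref{l:contact} and monotonicity,
$I(T,\Theta_i)=1$. Extend $I$ bilinearly to the formal real combinations of
$T,\Theta_1,\Theta_2,\Theta_3$. Let $P$ and $X$ be such combinations, where $P$
has positive coefficients. Log-concavity for $P$ and $P+\epsilon X$ gives
$I(P,X)^2\ge I(P,P)I(X,X)$. Letting $P\to T$, we see that
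\[
N(X,Y):=I(T,X)I(T,Y)-I(X,Y)
\]
is positive semi-definite.

Non-pluripolar products do not charge curves, so they satisfy the projection
formula for $f$. From $f_*\Theta_1=d\Theta_1$ and $\Theta_2=d^{-1}f^*\Theta_1$,
we get $I(\Theta_1,\Theta_1)=I(\Theta_1,\Theta_2)=I(\Theta_2,\Theta_2)$. Thus
$\Theta_1-\Theta_2\in\ker N$. B\l ocki's formula \cite{Bl00} for the maximum of
two bounded psh functions, applied to truncations, reads
\[
\langle\Theta_3\wedge\Theta_3\rangle
=\langle\Theta_3\wedge(\Theta_1+\Theta_2)\rangle-\langle\Theta_1\wedge\Theta_2\rangle .
\]
It gives $N(\Theta_3-\Theta_1,\Theta_3-\Theta_2)=0$, so
$\Theta_3-\Theta_1\in\ker N$ as well. Hence the three masses
$I(\Theta_i,\Theta_i)$ are equal, and they are at least $1/4$.

For $i=1,2$, Lemmas \ref{l:square} and \ref{l:contact} give
$\langle\Theta_i\wedge\Theta_i\rangle\le\mu$ and $u_i=u_3=0$ on $J$. By
domination, $u_1=u_3=u_2$.
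\end{proof}

\begin{proof}[Proof of Proposition \ref{p:web}]
Let $\M_n$ be the lift of $T\wedge S_n$ to $\J$. It dominates
$\sum_{Q\in\mathcal Q_r}\int T\wedge[\Gamma_\phi]\,d\nu_{n,Q}$, and
$T\wedge[\Gamma_\phi]$ depends continuously on $\phi$. By Lemma
\ref{l:geometric}, the mass of $\sum_{Q\in\mathcal Q_r}\M_Q$ can be made
arbitrarily close to $1$. Hence $(\M_n)$ is tight, and any limit $\M$ dominates
these sums. This gives {\bf (M2)}. As $\|\F_*\M_n-\M_n\|\le2/n$ for large $n$,
and $\mu$ does not charge the critical set, {\bf (M1)} holds.

We claim that $S$ has rank one almost everywhere for its trace measure. Its
absolutely continuous part satisfies
$S_{ac}\wedge S_{ac}\le\langle S\wedge S\rangle\le\mu$, so this product vanishes
by {\bf (L)}. Since $S$ is closed, the theorem of De Philippis and Rindler
\cite[Theorem 1.1]{DPR16} shows that the density $\alpha$ of its singular part
satisfies almost everywhere $\xi\wedge\alpha=0$ for some real covector
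$\xi\ne0$. So $\alpha\wedge\alpha=0$, which proves the claim. Let $\tau$ be the
kernel of $S$. Then {\bf (M3)} follows from $S_Q\le S$.

Let $m^j$ be the probability measure on $\P(T\P^2)$ obtained by lifting
$\omega_j\wedge S$ with $\tau$. By {\bf (M3)}, it dominates the lift of
$\sum_{Q\in\mathcal Q_r}\int\omega_j\wedge[\Gamma_\phi]\,d\nu_Q$ by tangent
directions. As $\omega_j\wedge[\Gamma_\phi]\to T\wedge[\Gamma_\phi]$, a
comparison of masses gives $m^j\to\int m_x\,d\mu$. By Lemma \ref{l:total}, every
local inverse branch of $f$ sends $m^j$ to $d^2m^{j+1}$. Passing to the limit
gives {\bf (M4)}.

Suppose that $c:=\Lel(S,y)>0$ for some $y$ in a nice ball $B$. By Lemma
\ref{l:total}, for every $n$ there are at least $d^{2n}/2$ points with Lelong
number $cd^{-n}$. This contradicts Demailly's inequality
$\sum_x\Lel(S,x)^2\le1$, valid for currents of mass one with no mass on curves
\cite{De92}. The first part of {\bf (M5)} follows.

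In particular, $\Pi_Q$ does not charge curves in $B$, because almost every graph
meets a given curve in a countable set. By Lemma \ref{l:square}, the measure
$\Pi_\phi|_B$ is carried by $J$ for almost every $\phi$. If it is non-zero, then
$u|_{\Gamma_\phi}\not\equiv-\infty$ by Lemma \ref{l:contact}, and
$\Pi_\phi\le S\wedge[\Gamma_\phi]$. On $J\subset\{u>-\epsilon\}$, the latter
measure equals $T_\epsilon\wedge[\Gamma_\phi]$. Since $u\le0$, we have
$T_\epsilon\wedge[\Gamma_\phi]\to T\wedge[\Gamma_\phi]$ as $\epsilon\to0$. This
proves {\bf (M5)}.
\end{proof}

\section{From the web to algebraic directions}\label{s:alg}

A \emph{multifoliation} is an algebraic surface $W\subset\P(T\P^2)$ whose
components all dominate $\P^2$. Its \emph{order} is the cardinality of a general
fibre $W_x$, so that foliations correspond to order one. It is \emph{invariant}
if $Df(W_x)=W_{f(x)}$ for general $x$. In this section $f$ is not a Latt\`es
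map, and $\M$ is given by Proposition \ref{p:web}. We prove the following
dichotomy.

\begin{proposition}\label{p:alg}
Either $f$ has an invariant multifoliation of order at least $2$, or it has a
unique invariant foliation and $\M$-almost every germ is tangent to it at its
base point.
\end{proposition}

\subsection{A criterion for algebraicity}

An \emph{invariant field} is a measurable family of non-empty finite sets
$E(x)\subset\P(T_x\P^2)$ with $Df(E(x))=E(f(x))$ for $\mu$-almost every $x$. By
ergodicity, their cardinality is a constant $N$.

\begin{lemma}\label{l:siu}
Let $E$ be an invariant field and $c>0$. Suppose that, along a sequence of
integers $n\to\infty$, there are polynomial vector fields $\xi_n$ of degree at
most $d^n$ and sets $A_n$ with $\mu(A_n)\ge c$ such that
\[
\sup_{x\in A_n}\dist\big([Df^n\xi_n(x)],E(f^n(x))\big)\to0 .
\]
Then some invariant multifoliation meets $E(x)$ for almost every $x$.
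\end{lemma}

\begin{proof}
The slope of $Df^n\xi_n$ is a rational function of degree $O(d^n)$. Let
$Y_n\subset\P^2\times\P^1$ be its graph. The divisor
$(f^n\times\mathrm{id})_*Y_n$ has bidegree $(O(d^{2n}),d^{2n})$. After division
by $d^{2n}$ and extraction, it converges to a positive closed current $\Theta$.

Since $f^*\mu=d^2\mu$, the set of points having at least $cd^{2n}/2$ preimages
in $A_n$ has measure at least $c/2$. So a set of points $y$ of positive measure
have this property for infinitely many $n$. Take a $c/4$-nice ball $B$ centered
at such a point $y$. Each inverse branch on $B$ contributes to our divisor a
closed hypersurface of $B\times\P^1$. At least $cd^{2n}/(4N)$ of them pass
within $o(1)$ of the same point of $\{y\}\times E(y)$. By Lelong's volume bound,
$\Theta$ has Lelong number at least $c/(4N)$ at that point.

By Siu's theorem, these points lie in a proper algebraic subset. Hence some
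irreducible multifoliation has positive mass for the invariant measure
$\int\sum_{e\in E(x)}\delta_e\,d\mu$. Distinct irreducible multifoliations meet
in a null set, so this one is periodic by Poincar\'e recurrence. The union of
its cycle is invariant, and meets $E(x)$ almost everywhere by ergodicity.
\end{proof}

\subsection{Equations of graphs along inverse branches}

For a convergent germ $\gamma$ at $x$, choose a unitary affine chart $(s,t)$
centered at $x$ in which $\gamma=\{t=\psi(s)\}$ with $\psi'(0)=0$. The
\emph{size} $\rho(\gamma)$ is the largest $\rho\le1$ such that $\psi$ is defined
and $|\psi'|\le1$ for $|s|<\rho$. We set $h_\gamma:=t-\psi(s)$. By {\bf (M2)},
$\M$-almost every germ has positive size.

Let $\hat\M$ be the natural extension of $\M$. A backward orbit
$\hat\gamma=(\gamma_{-n})$ lies over a backward orbit $\hat x$, with inverse
branches $g_n$. We write $h_n:=h_{\gamma_{-n}}$.

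\begin{lemma}\label{l:koenigs}
For $\hat\M$-almost every $\hat\gamma$, there are constants $c_n$ with
$|c_n|\le e^{Cn}$ such that the functions $\kappa_n:=c_n\,h_n\circ g_n$ satisfy
$d\kappa_n(x_0)=dh_0(x_0)$ and converge uniformly near $x_0$ to a reduced
equation $\kappa$ of $\gamma_0$.
\end{lemma}

\begin{proof}
By the Schwarz lemma and the inverse function theorem,
\[
|\log\rho(\F\gamma)-\log\rho(\gamma)|\le C\big(1+\big|\log|\Jac f(x)|\big|\big).
\]
The right-hand side is integrable. By Birkhoff's theorem and recurrence, both
$\log\rho(\gamma_{-n})$ and $\log|\Jac f(x_{-n})|$ are almost surely $o(n)$.

The function $U_n:=(h_n\circ f)/h_{n+1}$ is holomorphic and bounded by a uniform
constant on a ball of radius $e^{-o(n)}$ around $x_{-n-1}$. Moreover,
$|U_n(x_{-n-1})|\gtrsim|\Jac f(x_{-n-1})|$. By \eqref{e:contract} and Cauchy's
estimates, the quotient $U_n\circ g_{n+1}/U_n(x_{-n-1})$ tends to $1$
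exponentially fast on a small ball around $x_0$. With
$c_n:=\prod_{j<n}U_j(x_{-j-1})$, we have
\[
\kappa_n=h_0\prod_{j<n}\frac{U_j(x_{-j-1})}{U_j\circ g_{j+1}},
\]
and the lemma follows.
\end{proof}

A measure on a projective line is \emph{round} if it is the Fubini--Study
measure of some Hermitian metric.

\begin{lemma}\label{l:round}
The measures $m_x$ cannot be round for almost every $x$.
\end{lemma}

\begin{proof}
Suppose that they are. By {\bf (M4)}, $Df$ is conformal for the corresponding
measurable metrics. Also by {\bf (M4)}, the law of the direction of $\gamma_0$
given $x_{-n}$ is $m_{x_0}$ for all $n$. So this is also its law given $\hat x$.

Pick $\hat\gamma,\hat\gamma',\hat\gamma''$ independently over the same $\hat x$.
The law of this triple is invariant. By recurrence, along a subsequence, the
three germs at time $-n$ have sizes and mutual angles bounded from below, and
$Dg_n(x_0)$ has bounded distortion. The constants $c_n,c_n',c_n''$ are then
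comparable in modulus to $\|Dg_n(x_0)\|^{-1}$, which tends to infinity. Near
$x_{-n}$ we have, with uniform bounds,
\[
h_n''=\alpha_nh_n+\beta_nh_n'+O(|h_n|^2+|h_n'|^2).
\]
Composing with $g_n$ and multiplying by $c_n''$, we obtain
$\kappa''=\alpha\kappa+\beta\kappa'$. So $\gamma_0''$ is a line in the chart
$(\kappa,\kappa')$. By {\bf (M2)} and {\bf (M3)}, almost every line through
$x_0$ in this chart is tangent to $\tau$ almost everywhere near $x_0$.

Fix a small $\epsilon>0$. It follows that, for $\mu$-almost every $x$, the
points $y\in B(x,r)$ at which $\tau(y)$ makes an angle larger than $\epsilon$
with the complex line through $x$ and $y$ have volume $o(r^4)$. By Egorov's
theorem, this is uniform on a set of positive measure. That set contains points
$x,x'$ at an arbitrarily small distance $r>0$. But a definite proportion of the
points of $B(x,2r)\cap B(x',2r)$ are joined to $x$ and $x'$ by complex lines
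making an angle larger than $2\epsilon$. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:laminar}
Let $\G$ be an invariant foliation or the empty set. Suppose that
$\Supp m_x\setminus\G_x$ is a single direction $E(x)$ for almost every $x$. Then
some invariant multifoliation contains $E(x)$ for almost every $x$.
\end{lemma}

\begin{proof}
Choose $Q$ and a nice ball $B_0$ such that $\M_Q$ charges the germs based in
$B_0$ with direction $E$. Let $\nu$ be the restriction of $\nu_Q$ to the graphs
which are not leaves of $\G$.

\medskip\noindent
{\bf Claim.} Distinct graphs in $\Supp\nu$ do not meet in $B_0$.

\medskip
For $\nu$-almost every $\phi$, the graph $\Gamma_\phi$ has direction $E$ almost
everywhere for $T\wedge[\Gamma_\phi]$. By {\bf (M5)}, the same holds for
$\Pi_\phi|_{B_0}$. So almost every pair of graphs has only tangential
intersections in $B_0$. Transversality being open, this holds for every pair in
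$\Supp\nu$.

Suppose that $\phi_0\ne\phi_1$ in $\Supp\nu$ meet in $B_0$, over $z=a$, with the
least possible multiplicity $e\ge2$. For $\phi\in\Supp\nu$ close to $\phi_1$,
minimality gives $\phi-\phi_0=\psi_\phi^e$ near $a$, where $\psi_\phi$ is
univalent and close to $\psi_{\phi_1}$. By {\bf (M5)}, we can choose $\phi$ with
$\psi_\phi(a)\ne0$. The factors of
\[
\phi-\phi_1=\prod_{\zeta^e=1}(\psi_\phi-\zeta\psi_{\phi_1})
\]
then have pairwise distinct zeros, and those with $\zeta\ne1$ have a simple zero
near $a$. This transverse intersection is impossible, and the claim follows.

\medskip
Choose $\eta>0$ and a compact set $\mathcal L\subset\J$ with $\M(\mathcal L)>0$
as follows. Its germs have direction $E$ and size at least $\eta$, and each of
their discs of radius $\eta$ lies in $B_0$ and in a graph of $\Supp\nu$. Let $A$
be the set of their base points. There are a ball $B$ with $\mu(B)>0$ and a set
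$Y\subset\{\gamma_0\in\mathcal L,\ x_0\in B\}$ with $\hat\M(Y)>0$ such that, for
$\hat\gamma\in Y$, estimate \eqref{e:contract} holds on $B$ with a fixed
constant, $\kappa_n\to\kappa$ on $B$, and $d\kappa$ does not vanish on $B$.

For every continuous $\varphi$, the identity $f^*\mu=d^2\mu$ and
\eqref{e:contract} give
\[
\int_Y\int_B|\mathbf 1_A(g_n(y))-\mathbf 1_A(x_{-n})|\,d\mu(y)\,d\hat\M
\le2\|\mathbf 1_A-\varphi\|_{L^1(\mu)}+o(1).
\]
So the left-hand side tends to $0$. By recurrence,
$\limsup_n\hat\M(Y\cap\{\gamma_{-n}\in\mathcal L\})>0$. Hence there are
$\hat\gamma\in Y$ and a set of points $y\in B$ of positive measure such that
$\gamma_{-n}\in\mathcal L$ and $g_n(y)\in A$ for infinitely many $n$.

Take such a point $y$, with $\kappa(y)\ne0$ and $Dg_n(E(y))=E(g_n(y))$ for all
$n$. For large $n$ as above, $h_n(g_n(y))\ne0$. By the claim, $h_n$ has no zeros
on a disc of fixed radius centered at $g_n(y)$, tangent there to $E$, on which
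$|h_n|<1$. Apply Harnack's inequality to $-\log|h_n|$ on this disc. For a unit
vector $\xi\in E(y)$, we get
\[
\Big|\frac{d\kappa_n(y)\,\xi}{\kappa_n(y)}\Big|
\lesssim\|Dg_n(y)\|\,\log\frac{|c_n|}{|\kappa_n(y)|}=O(ne^{-an}).
\]
Thus $E(y)=\ker d\kappa(y)$ on a set $A'$ of positive measure.

We can assume that $A'$ lies in a Euclidean ball whose double is relatively
compact in $B$. By Birkhoff's theorem, we can also assume that $Df^n_y$ acts on
directions with Lipschitz constant at most $e^{Cn}$ for $y\in A'$. The Taylor
polynomial $\xi_n$ of degree $d^n$ of $(\partial_w\kappa,-\partial_z\kappa)$
approximates this field on $A'$ within $O(2^{-d^n})$. Lemma \ref{l:siu} applies
with $A_n=A'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:alg}]
Assume that the first alternative fails. A union of two invariant
multifoliations is invariant, so there is at most one, and it has order one.
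Call it $\G$, and set $\G=\emptyset$ if there is none.

The orbits of $\mathrm{PGL}_2(\C)$ on the probability measures on $\P^1$ are
locally closed \cite[Section 3.2]{Zi84}. By {\bf (M4)} and ergodicity, there are
measurable frames in which almost all the $m_x$ equal a fixed measure $m$. In
these frames, $Df$ takes values in the stabilizer $H$ of $m$.

Note also that every measurable vector field is a limit in $\mu$-measure of
polynomial ones. Indeed, we can approximate it by a field which is constant on
the slightly shrunk cubes of a grid, and apply Runge's theorem in each variable.

Suppose that $\Supp m$ has at least three points. Then $H$ is compact, and we
can assume that $H\subset\mathrm{PSU}(2)$. The inclusion is strict by Lemma
\ref{l:round}. So $H$ preserves a finite set with at least two points. After
removing $\G$, we obtain an invariant field $E$ disjoint from $\G$. The maps
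$Df^n$ are isometries in our frames, so a polynomial field which is close to $E$
stays close to it under all iterates. We restrict to the points $x$ at which the
frame at $f^n(x)$ has distortion below a large fixed constant, and apply Lemma
\ref{l:siu}. It gives an invariant multifoliation other than $\G$, a
contradiction.

Suppose that $\Supp m=\{0,\infty\}$. Then $Df^n_x$ has the form
$t\mapsto(a_n(x)t)^{\pm1}$. For each $n$, one of the sets $\{|a_n|\le1\}$ and
$\{|a_n|\ge1\}$ has measure at least $1/2$. We use a polynomial field close to
$0$ in the first case, and to $\infty$ in the second. As above, Lemma
\ref{l:siu} applies, and shows that one of the two directions is $\G$.

In all cases, $\Supp m_x\setminus\G_x$ has at most one element. By Lemma
\ref{l:laminar}, it is empty.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:complex}}\label{s:proof}

\subsection{Split maps and invariant foliations}

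A \emph{lift} of $f$ consists of a normal projective surface $X$, a finite map
$q\colon X\to\P^2$, and an endomorphism $F$ of $X$ which is injective on a
general fibre of $q$ and satisfies $q\circ F=f^l\circ q$ for some $l\ge1$. With
$\delta:=d^l$ and $H:=q^*\mathcal O(1)$, we have $F^*H=\delta H$ and
$\deg F=\delta^2$. For measures not charging curves, $q_*F^*=(f^l)^*q_*$. So
{\bf (L)} also holds for measures on $X$ with $F^*\lambda=\delta^2\lambda$.

We say that $f$ is \emph{split} if some lift admits a dominant rational map
$(\pi_1,\pi_2)\colon X\dashrightarrow\P^1\times\P^1$ with
$\pi_i\circ F=g_i\circ\pi_i$ for rational maps $g_1,g_2$. One may allow elliptic
curves as factors, since their endomorphisms descend to $\P^1$.

\begin{lemma}\label{l:factor}
Let $\pi$ be a dominant rational map from a lift to a smooth projective curve,
with $\pi\circ F=g\circ\pi$. Then $\deg g=\delta$. If these data are defined
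over $\Qb$, then $\hat h_g(\pi(x))\le C\,\hat h(q(x))$ wherever $\pi$ is
defined.
\end{lemma}

\begin{proof}
For a general fibre $D$, we have $\deg g\,(D\cdot H)=F^*D\cdot H=\delta\,(D\cdot H)$.
If $\pi$ is defined at $x$, so is $\pi\circ F$. As $F$ is open and $X$ is
normal, $\pi$ is then defined at $F(x)$. Hence the standard inequality
$h\circ\pi\le Ch_H+C$ holds along the orbit of $x$. It remains to divide by
$\delta^n$ and let $n\to\infty$.
\end{proof}

\begin{lemma}\label{l:known}
Theorem \ref{t:main} holds if $f$ is a Latt\`es map or is split.
\end{lemma}

\begin{proof}
By spreading out and specializing, we can take the auxiliary varieties and maps
over $\Qb$.

Let $f$ be a Latt\`es map, and $G$ the Galois group of $q\colon A\to\P^2$. Put
the origin at a fixed point of $F$. Then $\hat h\circ q$ is the N\'eron--Tate
height of $q^*\mathcal O(1)$, and it is quadratic because it is non-negative. By
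Theorem \ref{t:abelian}, $Z$ is the image of a torsion translate of an elliptic
subgroup. Since $H^{1,1}(A)^G\simeq H^{1,1}(\P^2)$ has dimension one, the linear
part of $G$ acts irreducibly on $\C^2$. The linear part of $F$ normalizes this
finite group, so one of its powers is scalar by Schur's lemma. That power of $F$
preserves every elliptic subgroup, and $Z$ is preperiodic.

Let now $f$ be split and not a Latt\`es map, and assume {\bf (Z)}. Let $\mu_i$
be the equilibrium measure of $g_i$. Applying {\bf (L)} to the pull-back of
$\mu_1\otimes\mu_2$, we see that $g_1$ and $g_2$ are not both Latt\`es maps. Let
$C$ be the image under $(\pi_1,\pi_2)$ of a component of $q^{-1}(Z_j)$, with $j$
large. It is a non-preperiodic curve, and it contains a small sequence by Lemma
\ref{l:factor}. In particular, it is neither horizontal nor vertical. By Yuan's
theorem, the pull-backs of $\mu_1$ and $\mu_2$ to $C$ are proportional. Since
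$\mu_i$ is absolutely continuous exactly when $g_i$ is a Latt\`es map
\cite{Zd90}, neither $g_i$ is a Latt\`es map. This contradicts Theorem
\ref{t:gny}.
\end{proof}

\begin{lemma}\label{l:foliation}
If a lift preserves a foliation with no rational first integral, then $f$ is a
Latt\`es map or is split.
\end{lemma}

\begin{proof}
Let $\xi$ be a rational vector field generating the foliation, and $D:=\dv\xi$.
Write $DF\,\xi=c\,\xi\circ F$, with $c$ rational. Then $D+R=\dv c+F^*D$ for an
effective divisor $R$, and so $R\cdot H=(\delta-1)D\cdot H$. If $D\cdot H>0$,
the leaves are algebraic by the theorem of Miyaoka and Bogomolov--McQuillan, see
\cite[Theorem 1]{KST07}. Therefore $R=0$, $D\cdot H=0$, and $F^*D\sim D$.

Let $\tilde D$ be the Mumford pull-back of $D$ to a resolution $\tilde X$. We
have $\tilde D^2=\delta^2\tilde D^2$, so $\tilde D$ is numerically trivial by
the Hodge index theorem. A multiple of $\tilde D$ lies in
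$\mathrm{Pic}^0(\tilde X)$. It is fixed by $F^*$, because a numerically trivial
exceptional divisor is zero. On holomorphic $1$-forms, $F^*$ multiplies the
Hermitian form $\int i\alpha\wedge\bar\alpha\wedge q^*\omega$ by $\delta$. Hence
it has finitely many fixed points in $\mathrm{Pic}^0(\tilde X)$, and $D$ is
torsion.

Write $mD=\dv a$ with $m\ge1$ minimal. Then $c^m(a\circ F)/a$ is constant. So
$F$ lifts to the cyclic cover defined by $a^{1/m}$, which is unramified in
codimension one and is again a lift of $f$. Replacing $\xi$ by $\xi/a^{1/m}$, we
can assume that $\xi$ is holomorphic and $c$ is constant.

Let $G\subset\mathrm{Aut}^0(X)$ be the Zariski closure of the flow $\varphi_t$
of $\xi$. It is connected and commutative. As there is no first integral, it has
an open orbit, which we identify with $G$. The relation
$F\circ\varphi_t=\varphi_{ct}\circ F$ extends to $F\circ g=\theta(g)\circ F$ for
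an isogeny $\theta$ of $G$, of degree $\delta^2$. The map $\theta$ is injective
on the unipotent part of $G$. That part cannot be $G$, since $\delta>1$. It
cannot have dimension one, by Lemma \ref{l:factor} applied to the quotient.
Three cases remain.

If $G$ is an abelian surface, {\bf (L)} applies to its Haar measure.

If $G=(\C^*)^2$, then $X$ is toric and $F$ permutes its boundary curves. A power
of $\theta$ preserves their stabilizers, which include two distinct subtori. The
two quotients show that $f$ is split.

Finally, let $G$ be an extension of an elliptic curve by $\C^*$, with class $L$.
By Lemma \ref{l:factor}, the induced isogeny $\theta_0$ of the elliptic curve
has degree $\delta$, and $\theta$ acts on $\C^*$ by $t\mapsto t^{\pm\delta}$. So
$\theta_0^*L=L^{\pm\delta}$. As $\deg\theta_0\ne\delta^2$, the class $L$ is
torsion. The character group of $G$ then has rank one. This gives a second
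invariant fibration, and $f$ is split.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Assume {\bf (Z)}. By Lemma \ref{l:known}, $f$ is neither a Latt\`es map nor
split. By Lemma \ref{l:foliation}, every invariant foliation on a lift is an
invariant fibration. Its base is rational or elliptic, by Lemma \ref{l:factor}.

Suppose that $f$ has an invariant multifoliation $W$ of order at least $2$.
Consider the surface of triples $(x,e,e')$, with $x$ general and $e\ne e'$ in
$W_x$. An iterate of $Df$ preserves one of its components. The normalization of
$\P^2$ in the function field of that component is a lift with two distinct
invariant foliations. So $f$ is split, a contradiction.

By Proposition \ref{p:alg}, almost every germ is thus tangent to the unique
invariant foliation. By uniqueness, this foliation is defined over $\Qb$. It is
given by a pencil $\pi\colon\P^2\dashrightarrow\P^1$ over $\Qb$, with
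$\pi\circ f=g\circ\pi$. By Lemma \ref{l:factor}, the images under $\pi$ of a
small sequence have canonical heights tending to $0$. No $Z_j$ lies in a fibre,
since that fibre would be preperiodic. Let $\Theta$ be the pull-back by $\pi$ of
the equilibrium measure of $g$. Yuan's theorem on the normalization of $Z_j$,
applied to the two canonical heights, gives
\[
T\wedge[Z_j]=c\,\Theta\wedge[Z_j],\qquad c=\frac{\deg Z_j}{\deg(\pi|_{Z_j})},
\]
outside the base points of $\pi$. The constant $c$ does not depend on $j$,
because $\deg g=d$.

Outside the base points, $T$ and $\Theta$ have continuous potentials. By
{\bf (M2)}, we get there $T\wedge[\Gamma_\phi]=c\,\Theta\wedge[\Gamma_\phi]$ for
every $\phi\in\Supp\nu_Q$. But almost every graph with
$T\wedge[\Gamma_\phi]\ne0$ is tangent to the pencil at uncountably many points.
It then lies in a fibre, so that $\Theta\wedge[\Gamma_\phi]=0$. Hence all the
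$\M_Q$ vanish, which contradicts {\bf (M2)}. \qed

\subsection{Proof of Theorem \ref{t:complex}}

We view $(f,Z)$ as the generic fibre of a family $(f_b,Z_b)$ over a smooth
irreducible variety $B$ over $\Qb$, with all $Z_b$ irreducible. We use the
specialization theorem of Yuan and Zhang \cite{YZ}, as in \cite{GNY19}: if the
preperiodic points are Zariski dense in $Z$, then, after shrinking $B$, the
curve $Z_b$ has canonical height zero for every $b\in B(\Qb)$. By Zhang's
inequalities and Theorem \ref{t:main}, each such $Z_b$ lands on a periodic cycle
of curves. It suffices to find $m\ne n$ such that $f_b^m(Z_b)=f_b^n(Z_b)$ for a
Zariski dense set of parameters $b$.

\medskip\noindent
{\bf Case 1.} For some $b_0\in B(\Qb)$, the cycle contains no critical curve.

A periodic curve contains infinitely many periodic points. So some
$f_{b_0}^n(Z_{b_0})$ contains a fixed point $x$ of an iterate $f_{b_0}^l$ with
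invertible differential. Embed a number field of definition in $\Q_p$, for a
large prime $p$. We replace $l$ by a multiple and rescale by $p$ an affine chart
centered at $x$. Then $f_b^l\equiv\mathrm{id}\pmod p$ on the closed unit
polydisc for $b=b_0$, hence for all nearby $b\in B(\Q_p)$. By \cite{Po14}, for
every $\C_p$-point $y$ of the polydisc, the map $j\mapsto f_b^{lj}(y)$ extends
analytically to $\mathbb Z_p$.

The algebraic parameters $b$ near $b_0$ are Zariski dense. For each of them,
$Y:=f_b^n(Z_b)$ has infinitely many points in the polydisc, and $f_b^{lj}(Y)$
equals a fixed curve $Y'$ for infinitely many $j$. By Strassmann's theorem, the
whole $f_b^l$-orbit of each of these points lies in $Y'$. Thus
$Y=Y'=f_b^l(Y)$.

\medskip\noindent
{\bf Case 2.} For every $b\in B(\Qb)$, the cycle contains a critical curve.

Fix $b_0\in B(\Qb)$ and a curve $Y$ of the corresponding cycle. Choose $l$ and a
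smooth point $x\in Y$ such that $f_{b_0}^l$ fixes $Y$ and $x$, and is repelling
along $Y$ at $x$. The other eigenvalue is $0$, so $x$ is a saddle point. It
persists in a complex neighbourhood $U$ of $b_0$. After shrinking $U$, the
iterates of $Z_b$ accumulate on its local unstable manifold for all $b\in U$, by
the inclination lemma. For algebraic $b\in U$, this manifold therefore lies in
the cycle reached by $Z_b$, whose period must divide $l$.

After a finite base change and shrinking $B$, we can assume the following. The
components $C$ of the critical set, and those of the curves $f^{-l}(C)$, are
defined over $B$, with irreducible and distinct fibres. Moreover,
$f_b^l(C_b)=C_b$ holds either for all $b$ or for none. Pick an algebraic
parameter $b_1$ over $U$. Then $f_{b_1}^m(Z_{b_1})=C_{b_1}$ for some $m$ and
some component $C$ fixed by $f^l$.

Let $P_b$ be an equation of $C_b$. As $P_b^2$ divides $P_b\circ f_b^l$, the set
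$N_b:=\{\|P_b\|<\epsilon\}$ is mapped into itself by $f_b^l$ and is uniformly
attracted to $C_b$, for small $\epsilon$ and $b$ near $b_1$. We can also ensure
that $N_b$ contains $f_b^m(Z_b)$, and no component of $f_b^{-l}(C_b)$ other than
$C_b$. For algebraic $b$ near $b_1$, the curve $f_b^m(Z_b)$ is preperiodic, so
it lands on $C_b$ while staying in $N_b$. It is therefore equal to $C_b$, and
$f_b^{m+l}(Z_b)=f_b^m(Z_b)$. These parameters are Zariski dense. \qed

\end{document}
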